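# A short proof that random k-SAT solutions can be sampled in almost-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** He, Wu and Yang proved that the solutions of a random $k$-CNF formula can be sampled in almost-linear time up to density $2^{k/3}/\mathrm{poly}(k)$. We give a short, self-contained proof of their theorem. The sampler simulates the inductive proof of the Lovász local lemma. Its analysis needs two first-moment estimates and one potential inequality. The same proof works up to density $\Omega(2^k/k^4)$.

## 1. Results

Let $\Phi$ have $m=\alpha n$ clauses on a set $V$ of $n$ variables. Each clause is a disjunction of $k$ independent uniform literals. Let $\mu_\Phi$ be the uniform distribution on the solutions of $\Phi$. "Error" means total variation distance from $\mu_\Phi$, and $\mathrm{poly}$ denotes a fixed polynomial.

**Theorem 1** (He, Wu and Yang [9, Theorem 1.3]). *There is an algorithm with input $(\varepsilon,k,\alpha,n,\Phi)$ for which the following holds. Let $\varepsilon\in(0,1)$, $k\ge2^{20}$, $n\ge 2^k$ and $\alpha\le\xi\,2^{k/3}/k^{50}$, where $2^{-k/8}\le\xi\le1$. The algorithm runs in time*
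$$(n/\varepsilon)^{1+\xi/k}\,\xi^{-1}\,\mathrm{poly}(k,\alpha,\log(n/\varepsilon)).$$
*With probability $1-o(1/n)$ over $\Phi$, either $\Phi$ is unsatisfiable or the output has error at most $\varepsilon$.*

The hypothesis in [9] is $n\ge2^{\Omega(k)}$ with an unspecified absolute constant. We take that constant to be $1$.

### Previous work

| Source | Density up to | Time |
|---|---|---|
| Galanis, Goldberg, Guo, Yang [7] | about $2^{k/300}$ | $n^{\mathrm{poly}(k,\alpha)}$ |
| Chen et al. [2] | $2^{0.039k}$ | almost linear |
| He, Wu, Yang [9] | $2^{k/3}/k^{50}$ | as in Theorem 1 |
| Chen, Lonkar, Wang, Yang, Yin [3] | $2^k/\mathrm{poly}(k)$ | $(n/\varepsilon)^{\mathrm{poly}(k,\alpha)}$ |
| He, Li, Yang [8] | $2^k/k^{16}$ | expected $n^{2+O(2^{-k})}\mathrm{poly}(k,\alpha,\log n)$, for $\varepsilon\ge n^{-O(1)}$ |

Liu, Wang, Yin, Zhang and Zhou [11] give a near-linear exact sampler when $4ep(\Delta+1)^2\le1$. Here $p$ is the maximum violation probability and $\Delta$ is the maximum dependency degree. This condition fails for random formulas, where $\Delta$ is unbounded. None of the other results listed implies Theorem 1, and I know of no proof of it besides the original.

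### What is new

We deduce Theorem 1 from the following result.

**Theorem 2.** *There is an algorithm for which the following holds. Let $k\ge2^{20}$, $n\ge2^k$ and $\alpha\le2^{k-36}/k^4$, and put*
$$\gamma=6k^2\,2^{33-k},\qquad \varepsilon_0=\exp(-n/2^{k/4}).$$
*With probability at least $1-4/n^2$, the formula $\Phi$ is satisfiable, the expected running time on $\Phi$ is at most $n^{1+\gamma}\mathrm{poly}(k,\alpha,\log n)$, and the output has error at most $\varepsilon_0$.*

This improves the density, running time and error of [8]. As in [9], the signs of the literals may be chosen adversarially.

The main contribution is the proof. The argument in [9] uses nine structural propositions, variable freezing, an external Bernoulli factory, and witnesses that must be constructed, pruned and counted. The argument in [8] uses a polymer expansion, a spectral-gap estimate and a parity pairing of signed terms. Three observations replace this machinery.

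1. If we only ever assign *closed* sets of variables, every formula we meet obeys the same local-lemma bound. The same closure rule handles the high-degree variables.
2. The identity that proves this bound has only nonnegative factors, and each factor can be simulated directly.
3. A one-step potential inequality controls the whole recursion, so no witnesses are counted.

Beyond elementary probability, we use only Cayley's formula and Hall's marriage theorem.

**Borrowed ideas.** The set $B$ below follows [4, 7], and estimates like Lemma 3 appear in [7, 8, 9]. Lemma 5 is the Erdős–Lovász induction [6]. The procedure Move is modelled on the constraint-wise coupling of Wang and Yin [12], also used in [3]. Exact sampling by recursive insertion and deletion of constraints appears in [11]. Recursing only with small probability follows Anand and Jerrum [1]. Simulating a reciprocal by a geometric series is a standard device; see for example [10].

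## 2. The hypergraph

Assume the hypotheses of Theorem 2, and set
$$w=k-24,\qquad x=2^{1-w},\qquad D=\frac1{256kx}=\frac{2^{k-33}}k,$$
$$A=3k^3\alpha+2k,\qquad \delta=2^{-k/8},\qquad L=\lceil n2^{-k/6}\rceil .$$
Then $A\le D/2$, $\gamma=6k/D\le 1$, $L\ge n^{5/6}\ge6\ln n$ and $5kL\le\delta n$.

Write $V(c)$ and $V(K)$ for the variables of a clause $c$ and of a set of clauses $K$. Let $\deg v$ be the number of clauses containing $v$, and let $\deg U=\sum_{v\in U}\deg v$. Two clauses are adjacent if they share a variable.

**Lemma 3.** *With probability at least $1-4/n^2$:*

*(a) every set $K$ of at most $\delta n$ clauses has $|V(K)|\ge(k-12)|K|$;*

*(b) every connected set $K$ of clauses has $\deg V(K)\le A|K|+3k\ln n$.*

*Proof.* (a) Expose the $ks$ variable occurrences of $s\le\delta n$ given clauses one at a time. Each repeats an earlier one with conditional probability at most $ks/n$. So the probability that some $s$ clauses have at least $12s$ repeats is at most
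$$\binom ms\binom{ks}{12s}\Big(\frac{ks}n\Big)^{12s}\le\Big(e\alpha k^{24}(s/n)^{11}\Big)^s\le(s/n)^{2s},$$
since $e\alpha k^{24}\delta^9\le1$. The sum over $s$ is at most $n^{-2}\sum_{s\ge1}s^24^{1-s}<3/n^2$.

(b) Fix a set $K$ of $s$ clause indices. A given tree on $K$ is present in the adjacency graph with probability at most $(k^2/n)^{s-1}$, as one sees by exposing clauses from the root outwards. There are $s^{s-2}$ such trees.

Let $t(K)$ count the clauses outside $K$ that meet $V(K)$. Given the clauses of $K$, each other clause does so independently with probability at most $k^2s/n$. So the conditional expectation of $e^{t(K)}$ is at most $e^{2k^2\alpha s}$. Using $\binom ms s^{s-2}\le(em)^s$ and $ye^{-y}\le1/e$, we get
$$\mathbb E\sum_{K\text{ connected}}e^{t(K)-(3k^2\alpha+1)|K|}\le\frac n{k^2}\sum_{s\ge1}\big(k^2\alpha\, e^{-k^2\alpha}\big)^s\le n .$$
By Markov's inequality, with probability at least $1-n^{-2}$ every term of the random sum is at most $n^3$. Now use $\deg V(K)\le k(|K|+t(K))$. ∎

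From now on $\Phi$ is fixed and satisfies (a) and (b). We discard tautological clauses and repeated literals, which preserves (a), (b) and $\mu_\Phi$. Clauses keep their indices, so equal clauses count as distinct.

Let $H=\{v:\deg v>D\}$. In a list of distinct clauses, call a variable of a clause *new* if it lies neither in $H$ nor in an earlier clause. The list is an *$\ell$-list* if all but at most $\ell$ of its clauses have fewer than $w$ new variables.

**Lemma 4.** *Let $K$ be a connected component of an $\ell$-list with $\ell\le L$, and let $y=\deg V(K)/D$. Then*
$$13|K|\le y+25\ell\qquad\text{and}\qquad |K|+y\le3\ell+\gamma\ln n .$$

*Proof.* Induct on the length of the list. Deleting the last clause leaves an $\ell$-list, and that clause joins at most $k$ of its components. Hence $|K|\le1+k(3L+\gamma\ln n)\le\delta n$, so (a) applies to $K$.

Each variable of $V(K)\setminus H$ is new in some clause of $K$, and $|V(K)\cap H|\le y$. Therefore
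$$(k-12)|K|\le|V(K)|\le y+(k-25)|K|+25\ell,$$
which is the first inequality. By (b), $y\le|K|/2+(\gamma/2)\ln n$. Together these give $|K|\le2\ell+(\gamma/25)\ln n$, and the second inequality follows. ∎

## 3. Closed sets and the local lemma

To *absorb* a clause into a set means to add all its variables to the set. Start from $B=H$. While some clause has between $1$ and $w-1$ variables outside $B$, absorb it into $B$.

With $B$ now fixed, call a clause *bad* if all its variables lie in $B$, and *long* if it has at least $w$ variables outside $B$. Every clause of $\Phi$ is bad or long.

The bad clauses form a $0$-list if we put the absorbed ones first, in order. Summing the first inequality of Lemma 4 over the components shows that
$$\text{there are at most }km/(13D)\text{ bad clauses.}\tag{1}$$
By the second inequality, each component has at most $\delta n$ clauses. So (a) and Hall's theorem match every bad clause to a variable of its own. Hence the bad clauses are simultaneously satisfiable.

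Call $P\subseteq V$ **closed** if every clause that meets $P$ either lies inside $P$ or has at least $w$ variables outside $P\cup B$. The empty set is closed.

For closed $P$, let $\Phi_P$ consist of the clauses not inside $P$, with their literals on $P$ erased. Each clause of $\Phi_P$ is either long or an unchanged bad clause of $\Phi$.

For $F\subseteq\Phi_P$, let $\mu_F$ be uniform on the solutions of $F$ in $\{0,1\}^{V\setminus P}$. We write $\mu_F(\neg c)$, $\mu_F(G)$ and $\mu_F(\tau)$ for the probabilities of violating a clause $c$, satisfying a formula $G$, and extending a partial assignment $\tau$.

**Lemma 5.** *Let $P$ be closed and $F\subseteq\Phi_P$. Then $F$ is satisfiable, and $\mu_F(\neg c)\le x$ for every long $c\in\Phi_P$.*

*Proof.* Induct on $|F|$. If $F$ has only bad clauses, it is satisfiable. Otherwise take a long $b\in F$. By induction $\mu_{F\setminus\{b\}}(\neg b)\le x<1$, so $F$ is satisfiable.

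Let $W$ consist of the first $w$ variables of $c$ outside $B$. Let $b_1,\dots,b_j$ be the clauses of $F$ that meet $W$. They are all long. Also $j\le kD$, so $(1-x)^j\ge\frac12$. Put
$$F_i=F\setminus\{b_{i+1},\dots,b_j\},\qquad r_i=\mu_{F_{i-1}}(\neg b_i).$$
By induction $r_i\le x$. For every event $\mathcal E$, the chain rule gives
$$\mu_F(\mathcal E)=\mu_{F_0}(\mathcal E\wedge F)\prod_{i=1}^j\frac1{1-r_i}.\tag{2}$$
No variable of $W$ occurs in $F_0$. Hence $\mu_F(\neg c)\le2^{-w}(1-x)^{-j}\le x$. ∎

A satisfiable set of $s$ clauses can be satisfied by fixing at most $s$ variables. We will use this in the following form:
$$\text{a uniform assignment satisfies such a set with probability at least }2^{-s}.\tag{3}$$

## 4. An exact sampler

Each procedure below works at some *level* $P$, which is a closed set, on subsets of $\Phi_P$.

Given $c\in\Phi_P$, form a closed set $P'$ as follows. Start from $P\cup V(c)$. While some clause breaks the condition for being closed, absorb the first such clause. Put $U=P'\setminus P$, so that $U\supseteq V(c)\ne\emptyset$. The symbols $P'$ and $U$ always refer to the current pair $(P,c)$.

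For $F\subseteq\Phi_P$, let $F^*$ be the set of its clauses that avoid $U$. For $\tau\in\{0,1\}^U$, obtain $F^\tau$ by deleting the clauses satisfied by $\tau$ and erasing the remaining literals on $U$. Then $F^*\subseteq\Phi_{P'}$ and $F^*\subseteq F^\tau$. Because $P'$ is closed,
$$\text{each clause of }F^\tau\setminus F^*\text{ is empty or is a long clause of }\Phi_{P'}.\tag{4}$$

Calls on formulas with a superscript are made at level $P'$, and all other calls at level $P$. Every random choice uses fresh randomness. The brackets ⟦ ⟧ only mark units of work for Section 5.

The central procedure is Violate. It produces a violation of $c$ with $1/x$ times the true probability, so it only needs to be called with probability $x$.

**Test$(F,G)$**, where $F\subseteq G$ and each clause of $G\setminus F$ is empty or a long clause of $\Phi_P$.

1. If $G$ has an empty clause, return false.
2. For each $c\in G\setminus F$ in turn:
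   - With probability $x$, run ⟦Violate$(F,c)$⟧ and return false if its result is not $\bot$.
   - Add $c$ to $F$.
3. Return true.

**Draw$(F,c)$.** Repeatedly choose a uniform $\tau\in\{0,1\}^U$ until Test$(F^*,F^\tau)$ is true. Return $\tau$.

**Violate$(F,c)$**, where $c$ is long. Take $W$, $b_1,\dots,b_j$ and $F_0,\dots,F_j$ as in Lemma 5.

1. With probability $1-\frac12(1-x)^{-j}$, return $\bot$.
2. For $i=1,\dots,j$, choose $t\ge0$ with probability $(1-x)x^t$, and make $t$ runs of ⟦Violate$(F_{i-1},b_i)$⟧. If any run returns $\bot$, return $\bot$.
3. Let $\tau\leftarrow$ Draw$(F_0,c)$. Overwrite $\tau$ on $W$ so that the literals of $c$ on $W$ are false.
4. If $\tau$ violates $c$ and Test$(F_0^\tau,F^\tau)$ is true, return $\tau$. Otherwise return $\bot$.

**Move$(F,G,X)$**, where the clauses of $F\setminus G$ are long and $X$ is a solution of $F$.

1. For each $c\in F\,\triangle\,G$ in turn, put $E=F\setminus\{c\}$ and do the following:
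   - *Addition.* If $c\notin F$ and $X$ violates $c$, do ⟦$\tau\leftarrow$ Draw$(F\cup\{c\},c)$; install $\tau$⟧.
   - *Deletion.* If $c\in F$, then with probability $x$ do ⟦$\tau\leftarrow$ Violate$(E,c)$; if $\tau\neq\bot$, install $\tau$⟧.
   - Replace $F$ by $F\,\triangle\,\{c\}$.
2. Return $X$.

To *install* $\tau$, write $X=(\sigma,Y)$ with $\sigma\in\{0,1\}^U$, and set
$$X\leftarrow\big(\tau,\ \mathrm{Move}(E^\sigma,E^\tau,Y)\big).$$

**The sampler** runs Move$(\emptyset,\Phi,X)$ at level $\emptyset$, with $X$ uniform on $\{0,1\}^V$.

**Lemma 6.** *All four procedures halt almost surely, and:*

- *Draw$(F,c)$ returns each $\tau\in\{0,1\}^U$ with probability $\mu_F(\tau)$.*
- *Violate$(F,c)$ returns each $\tau\in\{0,1\}^U$ that violates $c$ with probability $\mu_F(\tau)/x$, and otherwise returns $\bot$.*
- *Test$(F,G)$ is true with probability $\mu_F(G)$.*
- *If Move starts with $X\sim\mu_F$, then $X\sim\mu_F$ for the current $F$ after every step.*

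*In particular, the output of the sampler has law exactly $\mu_\Phi$.*

*Proof.* Use downward induction on $|P|$. Since $P'\supsetneq P$, we may assume all claims at level $P'$. By (4), the calls made there meet the requirements on long clauses.

*Draw.* A round returns $\tau$ with probability $2^{-|U|}\mu_{F^*}(F^\tau)$. This is proportional to the number of solutions of $F$ that extend $\tau$. It is positive for some $\tau$, since $F$ is satisfiable.

*Violate.* Induct also on $|F|$, and fix $\tau$ violating $c$. Step 1 is passed with probability $\frac12(1-x)^{-j}\le 1$. A run of Violate$(F_{i-1},b_i)$ avoids $\bot$ with probability $r_i/x$. So step 2 is passed with probability
$$\prod_{i=1}^j\ \sum_{t\ge0}(1-x)x^t(r_i/x)^t=\prod_{i=1}^j\frac{1-x}{1-r_i}.$$
No variable of $W$ occurs in $F_0$, so step 3 produces $\tau$ with probability $2^w\mu_{F_0}(\tau)$. If this is positive, then $F_0^\tau$ has no empty clause, and step 4 accepts with probability $\mu_{F_0}(F\mid\tau)$. By (2), the product of these four probabilities is $2^{w-1}\mu_F(\tau)=\mu_F(\tau)/x$.

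*Test.* Once reached, the clause $c$ causes rejection with probability $x\cdot\mu_F(\neg c)/x=\mu_F(\neg c)$, for the current $F$. Apply the chain rule.

*Move.* Consider an installation. Both $\sigma$ and $\tau$ extend to solutions of $E$, so $E^\sigma,E^\tau\subseteq\Phi_{P'}$. Since $V(c)\subseteq U$, the law of $Y$ given $\sigma$ and $\tau$ is $\mu_{E^\sigma}$. By induction, the new $X$ has law $\mu_E(\cdot\mid\tau)$.

In an addition, if $X$ satisfies $c$, its conditional law is already $\mu_{F\cup\{c\}}$. Otherwise we install a sample from the marginal of $\mu_{F\cup\{c\}}$ on $U$, which gives the same law.

In a deletion, each $\tau$ violating $c$ is installed with probability $\mu_E(\tau)$. With the remaining probability $1-\mu_E(\neg c)$ we keep $X$, whose law is $\mu_E$ conditioned on satisfying $c$. This mixture is $\mu_E$. ∎

## 5. Running time

A *job* is one execution of a bracketed block. It has a level $P$ and a clause $c$, and hence sets $P'$ and $U$. Its *children* are the jobs nested directly inside it. The outermost jobs have depth $1$. There are at most $m$ of them, all at level $\emptyset$.

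Define the monotone potential
$$\|P\|=\#\{\text{clauses of }\Phi\text{ inside }P\}+\frac{\deg P}D .$$

**Lemma 7.** *Every job of depth $\ell\le L$ has $\|P'\|\le3\ell+\gamma\ln n$ and $\deg P'\le3A(\ell+\ln n)$.*

*Proof.* Let $(P_1,c_1),\dots,(P_\ell,c_\ell)$ be the chain of nested jobs ending in the given one. View each $c_i$ as an original clause of $\Phi$. Then $P_1=\emptyset$, $P_{i+1}\in\{P_i,P_i'\}$, and $c_{i+1}$ meets $P_i'$. List the following clauses, skipping repeats:

1. the $0$-list of bad clauses;
2. for $i=1,\dots,\ell$, the clause $c_i$ and then the clauses absorbed in forming $P_i'$;
3. all clauses inside $P_\ell'$.

After item 1, no variable of $B$ is new. So only the $c_i$ can have $w$ or more new variables, and this is an $\ell$-list.

Apart from $c_1$, every clause named in items 2 and 3 meets an earlier clause named in item 2. They therefore lie in one component $K$. This component contains all clauses inside $P_\ell'$, and $P_\ell'\subseteq V(K)$. Lemma 4 gives the first bound. It also gives $|K|\le3\ell+\ln n$, so (b) gives the second. ∎

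**Lemma 8.** *The expected number of rounds of Draw is at most $e^{\|P'\|-\|P\|}$. Moreover, for every $\ell\ge1$,*
$$\mathbb E\sum_{\text{jobs of depth }\ell}e^{-\|P\|}\le m\,64^{1-\ell}.\tag{5}$$

*Proof.* Fix $(P,c)$. Let $d=\deg U$, and let $s$ count the clauses inside $P'$ but not inside $P$. Then $\|P'\|-\|P\|=s+d/D$.

By (3), a uniform $\tau$ leaves no empty clause in $F^\tau$ with probability at least $2^{-s}$. In that case $F^\tau\setminus F^*$ consists of at most $d$ long clauses. By Lemma 5, the test then succeeds with probability at least $(1-x)^d$. So the expected number of rounds is at most
$$M:=2^s(1-x)^{-d}\le e^{s+2xd}\le e^{s+d/D}.$$

Call an addition job *proper* if its input $X$ has law $\mu_F(\cdot\mid\neg c)$, and a deletion job proper if $X\sim\mu_F$. The other jobs do not read $X$ and are always proper. By Lemma 6 and its proof, each outermost job and each child of a proper job is proper, conditionally on being started at a given place with given $(P,F,c)$.

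Consider a proper job. Its children at level $P$ come from step 2 of a single call of Violate. Their expected number is at most $kDx/(1-x)\le1/128$.

Its children at level $P'$ come from the tests in at most one Draw, at most one further Test, and at most one Move. Each such Test or Move goes through at most $d$ long clauses. Each of these clauses starts a job with probability at most $x$. For additions this follows from Lemmas 5 and 6, and in the other cases it holds by construction. So the expected number of these children is at most
$$(M+2)xd\le3Mxd\le\frac{Me^{384xd}}{128}\le\frac{e^{s+d/D}}{128},$$
where we used $z\le e^z$ and $386x\le1/D$.

Adding the two contributions gives
$$\mathbb E\sum_{\text{children}}e^{-\|\text{level of the child}\|}\le\frac1{64}\,e^{-\|P\|}.$$
Now (5) follows by induction on $\ell$ and linearity of expectation. No independence between jobs is needed. ∎

**Proof of Theorem 2.** The formula is satisfiable by Lemma 5. Run the sampler, but stop with an arbitrary output if it is about to start a job of depth $L+1$.

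*Error.* The level of such a job is contained in its parent's set $P'$. By Lemma 7, its potential is at most $3L+\gamma\ln n$. By (5) and $e^3/64<1/3$, the expected number of such jobs in the unstopped sampler is at most
$$m\,64^{-L}e^{3L}n^\gamma\le n^3\,3^{-L}\le e^{-L/2}\le\varepsilon_0 .$$
The unstopped sampler is exact, so the error is at most $\varepsilon_0$.

*Time.* Building incidence lists, computing $B$ with one counter per clause, and running the outermost loop take time $n\cdot\mathrm{poly}(k,\alpha,\log n)$.

Keep $X$, the level and the current set of clause indices in global tables, edited in place. A call restores the last two tables on return. Test and Move are handed the list of clauses in which their two formulas differ.

Apart from the work of its children, a job then touches only $U$ and the at most $d=\deg U$ clauses that meet it. This includes computing $P'$: since $P$ is closed, only a clause meeting a newly added variable can need absorbing. All coin biases are rationals with $O(kd)$ bits, so the coins can be tossed exactly in expected time $\mathrm{poly}(k,d)$.

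By Lemmas 7 and 8, the expected work of a job of depth $\ell\le L$, excluding its children, is therefore at most
$$e^{\|P'\|-\|P\|}\,\mathrm{poly}(k,d,\log n)\le e^{-\|P\|}\,e^{3\ell}n^\gamma\,\mathrm{poly}(k,\alpha,\ell,\log n).$$
By (5), the total expected work is at most
$$64\,m\,n^\gamma\sum_{\ell\ge1}3^{-\ell}\,\mathrm{poly}(k,\alpha,\ell,\log n)\le n^{1+\gamma}\,\mathrm{poly}(k,\alpha,\log n).\qquad∎$$

## 6. Proof of Theorem 1

The hypotheses of Theorem 1 imply those of Theorem 2, and $\gamma\le2^{-k/8}/k\le\xi/k$. Let $T$ be the bound on the expected time in Theorem 2. In both cases below, the algorithm outputs an arbitrary assignment if it reaches its cutoff. So the time bound holds for every $\Phi$. The error bound holds on the event of Lemma 3, which has probability $1-o(1/n)$.

**Case $\varepsilon\ge2\varepsilon_0$.** Run the algorithm of Theorem 2 for at most $\lceil2T/\varepsilon\rceil$ steps. By Markov's inequality, the error is at most $\varepsilon/2+\varepsilon_0\le\varepsilon$.

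**Case $\varepsilon<2\varepsilon_0$.** Try $\lceil(2/\varepsilon)\ln(1/\varepsilon)\rceil$ independent uniform assignments, and output the first solution found. Apply (1) and (3) to the bad clauses, and then Lemma 5 to the long clauses one at a time. This shows that each trial succeeds with probability at least
$$2^{-km/(13D)}(1-x)^m\ge e^{-km/D}\ge\varepsilon_0>\varepsilon/2 ,$$
where the middle inequality uses $\alpha\le2^{k/3}$. So all trials fail with probability at most $\varepsilon$, and otherwise the output is uniform.

In both cases the time is at most $n^{1+\gamma}\varepsilon^{-1}\mathrm{poly}(k,\alpha,\log(n/\varepsilon))$, which is within the bound of Theorem 1. ∎

## References

1. K. Anand, M. Jerrum. Perfect sampling in infinite spin systems via strong spatial mixing. *SIAM J. Comput.* 51 (2022).
2. Z. Chen, A. Galanis, L. A. Goldberg, H. Guo, A. Herrera-Poyatos, N. Mani, A. Moitra. Fast sampling of satisfying assignments from random $k$-SAT with applications to connectivity. arXiv:2206.15308.
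3. Z. Chen, A. Lonkar, C. Wang, K. Yang, Y. Yin. Counting random $k$-SAT near the satisfiability threshold. STOC 2025; arXiv:2411.02980.
4. A. Coja-Oghlan, A. Frieze. Analyzing Walksat on random formulas. *SIAM J. Comput.* 43 (2014).
5. R. Diestel. *Graph Theory*. Springer. (For Hall's marriage theorem.)
6. P. Erdős, L. Lovász. Problems and results on 3-chromatic hypergraphs and some related questions. In *Infinite and Finite Sets*, 1975.
7. A. Galanis, L. A. Goldberg, H. Guo, K. Yang. Counting solutions to random CNF formulas. *SIAM J. Comput.* 50 (2021).
8. K. He, Z. Li, K. Yang. Fast almost-uniform sampling of random $k$-SAT solutions. arXiv:2610.10474.
9. K. He, K. Wu, K. Yang. Improved bounds for sampling solutions of random CNF formulas. SODA 2023; arXiv:2207.11892.
10. A. Lee, A. Doucet, K. Łatuszyński. Perfect simulation using atomic regeneration with application to Sequential Monte Carlo. arXiv:1407.5770.
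11. H. Liu, C. Wang, Y. Yin, Y. Zhang, C. Zhou. A counting and sampling Lovász Local Lemma. arXiv:2608.08616.
12. C. Wang, Y. Yin. A sampling Lovász local lemma for large domain sizes. FOCS 2024.
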